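\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Exponential ergodicity of spin flip dynamics\\ with rapid stirring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

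\begin{abstract}
We study the stirring process on $\Z^d$, $d\geq1$, run at rate $N^2$ and
superposed with a spin flip dynamics whose rates are local, translation
invariant and strictly positive. We assume that the potential of the
associated reaction-diffusion equation has a single global minimum, which is
non-degenerate. The potential may have other wells, and the rates need not be
attractive. We prove that, for every sufficiently large $N$, the process has
exactly one invariant measure. Convergence to it is uniform in the initial
configuration and exponential in time, at any prescribed rate below the
curvature of the potential at its minimum. The main ingredient is a weighted
energy inequality for the discrete derivatives of the semigroup, which we close
by means of $v$-function estimates.
\end{abstract}

\section{Introduction}
A hydrodynamic limit describes a particle system on bounded intervals of time,
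in the limit where a scaling parameter diverges. The invariant measures arise
from the opposite order of limits: the parameter is fixed, the volume is
infinite, and time diverges. Fluctuations that are invisible in the first limit
occur with positive density in the second. It is therefore a basic question
whether the macroscopic equation determines the ergodic behavior of the
microscopic system. In this article we answer it for a generic
reaction-diffusion model with one species and positive rates.

\bigskip
\noindent\textbf{The model.}
Each site of $\Z^d$ is empty or occupied. Neighboring sites exchange their
contents at rate $N^2$, and each site flips at a positive rate which depends on
finitely many sites around it. This is the Glauber+Kawasaki process of De Masi,
Ferrari and Lebowitz \cite{DFL}. In general it is neither reversible nor
attractive, and its invariant measures are not explicit. When space is rescaled
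by $N$, the density follows the equation $\partial_tu=\Delta u-V'(u)$, where the
potential $V$ is a polynomial determined by the flip rates.

\bigskip
\noindent\textbf{The hydrodynamic equation and the invariant measures.}
For this equation the deepest well of $V$ invades all the others. One thus
expects that, for large but fixed $N$, the process has a single invariant
measure, close to the Bernoulli measure whose density minimizes $V$. This is an
instance of the general correspondence between spatial models and their
mean-field equations discussed in \cite{Du99}.

Durrett and Neuhauser \cite{DN} developed a block construction which turns
properties of the equation into survival, extinction and coexistence under rapid
stirring. It controls local densities, but it does not compare two solutions
with the same densities, so by itself it does not give uniqueness. Ferrari
\cite{Fe} proved exponential ergodicity for spin systems with stirring under a
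high noise condition on the flip rates. The closest result to ours is due to
Brassesco, Presutti, Sidoravicius and Vares \cite{BPSV}, who obtained ergodicity
under rapid stirring for attractive rates, in the presence of a metastable
state. On a torus of side $N$, the hydrostatic limit is studied in \cite{LT}, and
mixing times for attractive rates are studied in \cite{TT,Tr}. There the volume
is tied to the stirring rate, so rare fluctuations can be discarded. To our
knowledge, ergodicity on $\Z^d$ for general non-attractive rates has remained
open, even when $V$ has only one well.

We prove it in every dimension, for all positive local rates such that $V$ has a
unique global minimum and this minimum is non-degenerate; see
Theorem~\ref{thm:main}. We also show that the exponential rate of convergence can
be taken arbitrarily close to the rate predicted by the linearized equation.

\bigskip
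\noindent\textbf{The choice of the test functions and of the weights.}
Our argument has a parallel in the method by which Birmpa, Gon\c calves and
Tsagkarogiannis \cite{BGT} close the martingale problem for the fluctuations of a
stirring process with nonlinear boundary rates. They center the variables at the
solution of a closed discrete equation, control the terms of higher degree with
the $v$-functions of \cite{DP,FPSV}, and cancel the terms of degree one with a
test function that solves the backward \emph{linearized} equation.

Following them, we use a closed discrete equation and $v$-functions. We work
with the semigroup $P_t$ itself. The role of the test
function is played by the derivatives $\varphi_x=D_xP_{t-s}f$ with respect to the
occupation variables. They solve a backward linear system with random
coefficients, up to derivatives of higher order. Stirring makes these higher
order terms negligible, and it allows us to replace the coefficients by their
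averages over small boxes. The $v$-function estimates identify these averages
with $-V''(u)$. Hence $\sum_x\varphi_x^2$ is damped wherever the system is close
to the deepest well.

On $\Z^d$ there are always regions where this fails, and there the derivatives
may grow. We compensate for this with a random weight, defined by a variational
problem over space-time paths, which turns the energy into a submartingale.
Ergodicity is thereby reduced to an estimate on the time that a path can spend in
bad regions. This estimate concerns one trajectory of the process, so that a
block construction in the manner of \cite{DN} can prove it. No coupling of two
solutions is needed, and hence no monotonicity.

The energy computation is of Bakry--\'Emery type \cite{BE}. Triangular energy
estimates for iterated differences appear, in equilibrium, in \cite{GGMN}. We do
not use the estimates of \cite{BGT}; the $v$-function bounds that we need are
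proved in the Appendix.

\bigskip
\noindent\textbf{Future problems.}
Our result leaves out potentials with two deepest wells, for which one may expect
phase coexistence when $d\geq2$, and potentials with a degenerate minimum. The
positivity of the rates enters both the energy inequality and the nucleation of
the stable phase. It would be interesting to remove it, and to treat several
species, in order to prove complete convergence for the models of \cite{DN}.

\section{Statement of results}

\subsection{The model}
Let $\Omega=\{0,1\}^{\Z^d}$, and let $|\cdot|$ and $|\cdot|_2$ be the supremum and
Euclidean norms. We write $\eta^x$ for $\eta$ flipped at $x$, and $\eta^{x,y}$ for
$\eta$ with the values at $x$ and $y$ exchanged. Set
$\nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta)$. For a nearest neighbor edge
$e=\{x,y\}$ we write $\eta^e$ and $\nabla_e$, and $\sigma_e$ denotes the
transposition of $x$ and $y$. The translate by $x$ of a local function $g$ is
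denoted by $g_x$.

Fix $c:\Omega\to(0,\infty)$ depending only on the sites $|z|\leq r$, and let
$c_*=\min c$ and $c^*=\max c$. For a real number $N\geq2$, the process
$\{\eta_t\}_{t\geq0}$ has generator
\begin{equation}\label{eq:gen}
L_N=N^2L_0+L_G,\qquad L_0f=\sum_e\nabla_ef,\qquad
L_Gf(\eta)=\sum_xc_x(\eta)[f(\eta^x)-f(\eta)].
\end{equation}
Its semigroup is $P_t$, its filtration is $\mathcal F_t$, and $\E_\eta$ is the
expectation starting from $\eta$.

We use the following graphical construction. Each edge carries \emph{stirring
marks} at rate $N^2$. For $i=0,1$, each site carries \emph{flip marks} of label $i$
at rate $c^*$, each with an independent variable $U$ uniform on $[0,c^*]$. A flip
mark at $x$ sets $\eta(x)=i$ if $U\leq c_x(\eta)$, and does nothing otherwise. In
particular, a mark with $U\leq c_*$ acts regardless of the configuration.

Let $D_xf(\eta)$ be the value of $f$ when $\eta(x)$ is set to $1$, minus its value
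when $\eta(x)$ is set to $0$. These operators commute, and $D_xD_x=0$. For a finite
set $B$ let $D_B=\prod_{x\in B}D_x$. With $b_x=(1-2\eta(x))c_x$ we have
$L_Gf=\sum_yb_yD_yf$.

\subsection{Hydrodynamic limit}
Let $\nu_\rho$ be the Bernoulli product measure of density $\rho$, and for a local
function $g$ let $\widetilde g(\rho)=\int g\,d\nu_\rho$. The reaction term and the
potential are
\[
R(\rho)=\widetilde b_0(\rho),\qquad V(\rho)=-\int_0^\rho R(\rho')\,d\rho' .
\]
Note that $R(0)>0>R(1)$. The hydrodynamic equation is $\partial_tu=\Delta u+R(u)$,
see \cite{DFL}. We only need its closed discrete version
\begin{equation}\label{eq:closed}
\partial_su_s(x)=N^2\Delta u_s(x)+R(u_s(x)),\qquad x\in\Z^d,
\end{equation}
where $\Delta u(x)=\sum_{|y-x|_2=1}(u(y)-u(x))$. This equation preserves the
interval $[0,1]$ and satisfies the comparison principle. The microscopic
counterpart of $R'$ is the local function
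\begin{equation}\label{eq:beta}
\beta_x=\sum_yD_xb_y,\qquad\text{for which}\qquad
\widetilde\beta_0(\rho)=\sum_x\int D_xb_0\,d\nu_\rho=R'(\rho).
\end{equation}

\begin{center}
\textbf{Assumption 1.} $V$ attains its minimum on $[0,1]$ at a single point
$\rho_*$, and $\kappa:=V''(\rho_*)>0$.
\end{center}
Necessarily $0<\rho_*<1$, $R(\rho_*)=0$ and $R'(\rho_*)=-\kappa$.

\subsection{Ergodicity}
\begin{theorem}[Ergodicity under rapid stirring]\label{thm:main}
Let $d\geq1$, suppose that Assumption 1 holds, and let $0<\gamma<\kappa$. There is
$N_0$ such that, for every $N\geq N_0$, the process has a unique invariant measure
$\pi_N$. Moreover, there is $C_N<\infty$ such that, for every $f$ depending only on
the sites of a finite set $A$ and every $t\geq0$,
\begin{equation}\label{eq:main}
\sup_{\eta\in\Omega}\Big|P_tf(\eta)-\int f\,d\pi_N\Big|
\leq\sum_{x\in\Z^d}\|D_xP_tf\|_\infty
\leq C_N|A|^4\|f\|_\infty e^{-\gamma t}.
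\end{equation}
Finally, $\pi_N$ converges weakly to $\nu_{\rho_*}$ as $N\to\infty$.
\end{theorem}

The constant $C_N$ accounts for the time needed to leave the metastable wells. The
rate $\gamma$ is not affected by them.

\begin{remark}
Assumption 1 is generic. Take any positive local $c$ and add births at rate
$\alpha>0$. This adds $\alpha(1-\rho)^2/2$ to $V$, up to a constant. The minimum of
$V+\alpha(1-\rho)^2/2$ is concave in $\alpha$, and the minimizer is unique wherever
this concave function is differentiable. A degenerate minimum requires $-\alpha$ to
be a critical value of the non-constant rational function $R(\rho)/(1-\rho)$. Thus
Assumption 1 holds for all but countably many $\alpha$.
\end{remark}

\begin{remark}
Assumption 1 is not a high noise condition. Toom's model on $\Z^2$ has rate
$c=\one\{\eta(0)\neq\eta(e_1)=\eta(e_2)\}+\alpha_1(1-\eta(0))+\alpha_0\eta(0)$.
Without stirring it is non-ergodic for all small $\alpha_0,\alpha_1>0$, see
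\cite{Gr}. Its potential is an even quartic in $\rho-\frac12$, tilted by
$\frac12(\alpha_0-\alpha_1)\rho$. Hence Assumption 1 holds whenever
$\alpha_0\neq\alpha_1$.
\end{remark}

\subsection{Estimates on $v$-functions}
The symbol $\lesssim$ hides a constant independent of $N$, of time and of the
configuration. A quantity is \emph{negligible} if it is $O(N^{-K})$ for every $K$.
Throughout the article,
\[
\ell=\lfloor N^{1/4}\rfloor,\qquad a=\ell^{-1/2},\qquad
\Lambda=\{z\in\Z^d:|z|\leq\ell\}.
\]
We write $g^\ell_x=|\Lambda|^{-1}\sum_{z\in\Lambda}g_{x+z}$ and
$\eta^\ell(x)=|\Lambda|^{-1}\sum_{z\in\Lambda}\eta(x+z)$.

Let $S_\tau=e^{\tau\Delta}$, and let $\zeta_\tau$ be the process with generator $L_0$
started from a deterministic configuration. Its $v$-function of degree two is
\[
v(x,y,\tau)=\E\big[(\zeta_\tau(x)-S_\tau\zeta_0(x))
(\zeta_\tau(y)-S_\tau\zeta_0(y))\big],\qquad x\neq y .
\]

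\begin{lemma}\label{lem:v}
Uniformly in $\zeta_0$ and $x\neq y$, we have
$|v(x,y,\tau)|\lesssim(1+\tau)^{-1/2}\log(2+\tau)$.
\end{lemma}

For the full dynamics this yields bounds on centered moments of every degree.

\begin{theorem}\label{thm:v}
Let $u$ solve \eqref{eq:closed} with $u_0=\eta^\ell$. For every local function $g$
and every $j\geq1$ there is $C$ such that, for all $N$, $\eta$, $x$ and
$s\in[1/N,1]$,
\[
\E_\eta\Big[\big|g^\ell_x(\eta_s)-\widetilde g(u_s(x))\big|^j\Big]^{1/j}\leq Ca .
\]
\end{theorem}
Both results are proved in Appendix~\ref{ap:v}.

\section{Proof of Theorem \ref{thm:main}}
Fix $\gamma<\gamma_1<\gamma_2<\kappa$, a time $t>0$ and a local function $f$. For
$s\in[0,t]$ we write $F=F_s=P_{t-s}f$ and $\varphi_x=D_xF$, so that
$(\partial_s+L_N)F=0$.

Since the rates have finite range, $\|D_zF_s\|_\infty\leq C(f,t,N)e^{-|z|}$, see
\cite[Theorem I.3.9]{Li}. Moreover,
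$\|D_BF\|_\infty\leq2^{|B|}\min_{z\in B}\|D_zF\|_\infty$. These two bounds make all
the sums below absolutely and uniformly convergent.

\subsection{Auxiliary energies}
Let $\theta\in(0,1]$. A bounded function $w:\Z^d\to(0,\infty)$ is
\emph{admissible} if
\begin{equation}\label{eq:adm}
w(y)\leq e^{\theta|x-y|/N}w(x),\qquad|\Delta w(x)|\leq C_0\theta N^{-2}w(x)
\qquad\text{for all }x,y.
\end{equation}
Here $C_0$ is a constant depending only on $d$, fixed in Section~\ref{sec:weight}.
Put $w(B)=\sum_{z\in B}w(z)$ and define the following functions of $(s,\eta)$:
\[
\cE_k=\sum_{|B|=k}w(B)(D_BF)^2,\qquad
\cG_k=\sum_e\sum_{|B|=k}w(B)(D_B\nabla_eF)^2,
\]
\[
\cQ^w=\sum_{k=1}^6a^{k-1}\cE_k,\qquad
\cD=\sum_{k=1}^6a^{k-1}\big(N^2\cG_k+\cE_{k+1}\big).
\]
Observe that
\begin{equation}\label{eq:absorb}
\cQ^w-\cE_1\leq a\cD .
\end{equation}
The next inequality holds for every configuration, and involves no reference
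measure.

\begin{proposition}\label{prop:energy}
There are $\theta_0,C>0$, depending only on $d$ and $c$, such that for
$\theta\leq\theta_0$, large $N$ and every admissible $w$,
\[
(\partial_s+L_N)\cQ^w\geq
-\sum_xw(x)\big(2\beta^\ell_x+C(\theta+a^{1/2})\big)\varphi_x^2
+2\kappa\,(\cQ^w-\cE_1).
\]
\end{proposition}

It rests on two lemmas, proved in Appendices \ref{ap:gen} and \ref{ap:ex}. We write
$[D_B,L_G]=D_BL_G-L_GD_B$.

\begin{lemma}\label{lem:gen}
For small $\theta$ and $1\leq k\leq6$,
\begin{equation}\label{eq:bochner}
(\partial_s+L_N)\cE_k\geq\tfrac12N^2\cG_k+c_*\cE_{k+1}-C\theta\cE_k
-2\sum_{|B|=k}w(B)\,D_BF\;[D_B,L_G]F .
\end{equation}
Moreover,
\begin{gather}
\sum_{|B|=k}w(B)\big([D_B,L_G]F\big)^2\lesssim\sum_{j=1}^{k+1}\cE_j,\label{eq:comm}\\
[D_x,L_G]F=\beta_x\varphi_x+\sum_{0<|y-x|\leq r}D_xb_y
\big(\varphi_y-\varphi_x+(1-2\eta(x))D_xD_yF\big).\label{eq:comm1}
\end{gather}
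\end{lemma}

The second lemma says that $\varphi$ varies slowly in space, and that second
derivatives at nearby sites are small.

\begin{lemma}\label{lem:W}
For large $N$ we have $\cW\lesssim a\cD$, where
\[
\cW=\sum_xw(x)\Big\{\frac1{|\Lambda|}\sum_{z\in\Lambda}(\varphi_{x+z}-\varphi_x)^2
+\sum_{0<|y-x|\leq r}\big[(\varphi_y-\varphi_x)^2+(D_xD_yF)^2\big]\Big\}.
\]
\end{lemma}

\subsubsection{Estimation of the terms of higher degree}
For $2\leq k\leq6$, \eqref{eq:bochner}, \eqref{eq:comm} and Young's inequality give
\begin{equation}\label{eq:high}
(\partial_s+L_N)\cE_k\geq\tfrac12N^2\cG_k+\tfrac12c_*\cE_{k+1}-C\sum_{j=1}^k\cE_j .
\end{equation}
By \eqref{eq:absorb}, the errors satisfy
$\sum_{k=2}^6a^{k-1}\sum_{j\leq k}\cE_j\lesssim a(\cE_1+\cD)$.

\subsubsection{Estimation of the term of degree one}
By \eqref{eq:comm1} and the Cauchy-Schwarz inequality,
\[
\Big|\sum_xw(x)\varphi_x[D_x,L_G]F-\sum_xw(x)\beta_x\varphi_x^2\Big|
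\lesssim(\cW\cE_1)^{1/2}.
\]
Next we replace $\beta_x$ by its average. Since $\Lambda$ is symmetric,
\[
\sum_xw(x)(\beta^\ell_x-\beta_x)\varphi_x^2
=\sum_x\frac{\beta_x}{|\Lambda|}\sum_{z\in\Lambda}
\big(w(x+z)\varphi_{x+z}^2-w(x)\varphi_x^2\big).
\]
By \eqref{eq:adm}, this is $O((\cW\cE_1)^{1/2}+\ell N^{-1}\cE_1)$.
Lemma~\ref{lem:W} gives $(\cW\cE_1)^{1/2}\lesssim a^{1/2}(\cD+\cE_1)$, and
$\ell/N\leq a^{1/2}$.

We insert these bounds in \eqref{eq:bochner} for $k=1$, and add \eqref{eq:high}
multiplied by $a^{k-1}$. The result is
\[
(\partial_s+L_N)\cQ^w\geq\Big(\tfrac12\min(1,c_*)-Ca^{1/2}\Big)\cD
-\sum_xw(x)\big(2\beta^\ell_x+C(\theta+a^{1/2})\big)\varphi_x^2 .
\]
For large $N$ the first term exceeds $2\kappa a\cD$. In view of \eqref{eq:absorb},
this proves Proposition~\ref{prop:energy}.\qed

\subsection{The auxiliary submartingale}\label{sec:weight}
We now fix $\theta\leq\theta_0$ with $C\theta\leq\gamma_2-\gamma_1$, where $C$ is the
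constant of Proposition~\ref{prop:energy}. We set $C_1=2\|\beta_0\|_\infty+2\kappa$.

\begin{definition}
A site $z$ is \emph{bad} at time $s$ if $\beta^\ell_z(\eta_s)>-\gamma_2$. The set
$\cB$ consists of the pairs $(z,s)$ such that some site within distance $N$ of $z$
is bad at time $s$.
\end{definition}

Fix $x\in\Z^d$. A path $\Gamma$ from $(x,0)$ to $(z,s)$ is a piecewise constant
trajectory with finitely many jumps. Jumps may have any size, and are also allowed
at times $0$ and $s$. Let $|\Gamma|$ be the sum of the norms of the jumps, and define
\begin{equation}\label{eq:h}
h_s(z)=\sup_{\Gamma:(x,0)\to(z,s)}\Big\{C_1\int_0^s\one_\cB(\Gamma_{s'},s')\,ds'
-\frac\theta N|\Gamma|\Big\}.
\end{equation}
The supremum can be restricted to a countable family of paths, so $h$ is adapted.
Clearly $h_0(z)=-\theta|z-x|/N$. By concatenating and cutting paths we see that, for
$s<s'$,
\begin{equation}\label{eq:hprop}
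|h_s(z)-h_s(y)|\leq\frac\theta N|z-y|,\qquad
C_1\int_s^{s'}\one_\cB(z,s'')\,ds''\leq h_{s'}(z)-h_s(z)\leq C_1(s'-s).
\end{equation}
Fix a smooth function $\varrho\geq0$ supported in $[-1,1]^d$ with $\varrho(0)>0$. Let
$\varrho_N$ be the probability on $\Z^d$ proportional to $\varrho(\cdot/N)$. Our
weight is
\[
w_s(z)=e^{-2\gamma_1s}\sum_y\varrho_N(z-y)\,e^{h_s(y)} .
\]
It is bounded, and the first inequality of \eqref{eq:adm} follows from
\eqref{eq:hprop}. For the second, write
$\Delta w_s(z)=e^{-2\gamma_1s}\sum_y\Delta\varrho_N(z-y)(e^{h_s(y)}-e^{h_s(z)})$ and
use $|\Delta\varrho_N|\lesssim N^{-d-2}$. This fixes $C_0$, independently of $\theta$.
Thus $w_s$ is admissible. It is also locally Lipschitz in $s$, and for almost every
$s$,
\begin{equation}\label{eq:dw}
\partial_sw_s(z)\geq\big(-2\gamma_1+C_1\one\{z\text{ is bad at time }s\}\big)w_s(z).
\end{equation}

We apply Dynkin's formula to each $(D_BF_s)^2(\eta_s)$, multiply by the continuous
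process of bounded variation $w_s(B)$, and sum over $B$. By
Proposition~\ref{prop:energy} and \eqref{eq:dw}, the drift of $\cQ^{w_s}(s,\eta_s)$ is
at least
\begin{multline*}
\sum_zw_s(z)\varphi_z^2\Big(-2\beta^\ell_z+C_1\one\{z\text{ is bad}\}-2\gamma_1
-C(\theta+a^{1/2})\Big)\\+2(\kappa-\gamma_1)(\cQ^{w_s}-\cE_1).
\end{multline*}
We always have $-2\beta^\ell_z+C_1\one\{z\text{ is bad}\}\geq2\gamma_2$, so the drift is
nonnegative for large $N$. Therefore $\cQ^{w_s}(s,\eta_s)$ is a submartingale.

At time $0$ we have $w_0(x)\geq e^{-1}$. At time $t$ we have $F_t=f$, and only the sets
$B\subset A$ contribute. Consequently
\begin{equation}\label{eq:key}
\big(D_xP_tf(\eta)\big)^2\lesssim|A|^5\|f\|_\infty^2\sum_{z\in A}\E_\eta[w_t(z)].
\end{equation}

\subsection{Conclusion}
The following estimate is proved in Section~\ref{sec:bad}.

\begin{proposition}\label{prop:bad}
For every large $N$ there is $C_N$ such that, for all $\eta$, $x$, $z$ and $t$,
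\[
\E_\eta\big[e^{h_t(z)}\big]\leq C_N\,e^{2(\gamma_1-\gamma)t}\,e^{-\theta|z-x|/(4N)} .
\]
Moreover, for every $\eps>0$,
\begin{equation}\label{eq:dens}
\lim_{N\to\infty}\liminf_{t\to\infty}\sup_\eta\P_\eta\big(|\eta_t^\ell(0)-\rho_*|>\eps\big)=0 .
\end{equation}
\end{proposition}

Together with \eqref{eq:key}, it gives
\[
\|D_xP_tf\|_\infty\leq C_N|A|^{5/2}\|f\|_\infty\,e^{-\gamma t}
\sum_{z\in A}e^{-\theta|z-x|/(8N)} .
\]
Summing over $x$ we obtain the second inequality in \eqref{eq:main}. The oscillation
of the continuous function $P_tf$ is at most $\sum_x\|D_xP_tf\|_\infty$, and invariant
measures exist by compactness. This gives the first inequality for any invariant
measure, and hence uniqueness.

By uniqueness $\pi_N$ is translation invariant, so $\int g\,d\pi_N=\int g^\ell_0\,d\pi_N$
for every local $g$. Applying Theorem~\ref{thm:v} to $g$ and to $\eta(0)$ at time $1$,
and using stationarity, we get
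$\int g\,d\pi_N=\int\widetilde g(\eta^\ell(0))\,d\pi_N+O(a)$. By \eqref{eq:dens} this
converges to $\widetilde g(\rho_*)$.\qed

\section{Control of the bad set}\label{sec:bad}
In this section we prove Proposition~\ref{prop:bad}. Fix $\eps>0$, which may be taken
arbitrarily small, such that
\begin{equation}\label{eq:eps}
2C_1\eps\leq\gamma_1-\gamma,\qquad
R'\leq-\tfrac12(\kappa+\gamma_2)\ \text{ on }[\rho_*-\eps,\rho_*+\eps].
\end{equation}
From now on, constants may depend on $\eps$, $\theta$ and the $\gamma$'s. They depend on
$N$ only when this is indicated.

\subsection{Barriers}
We first construct expanding barriers in the manner of \cite{AW}. This is where we use
that $\rho_*$ is the global minimizer of $V$.

\begin{lemma}\label{lem:barrier}
For small $\eps$ there are $r_0,r_1,\mathsf v,\delta_1>0$ and smooth monotone functions
$\psi_\pm:\mathbb R\to[0,1]$ with the following properties. We have
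$\psi_\pm=\rho_*\pm\eps$ on $(-\infty,0]$, while $\psi_-=0$ and $\psi_+=1$ on
$[r_1,\infty)$. Let $N$ be large, let $\mathsf r(s)\geq r_0$ be Lipschitz with
$0\leq\mathsf r'\leq\mathsf v$, and set $U^\pm_s(z)=\psi_\pm(|z|_2/N-\mathsf r(s))$. If $u$
solves \eqref{eq:closed} and $U^-_0\leq u_0\leq U_0^+$, then
\[
U^-_s\leq u_s\leq U^+_s\quad\text{for }s\in[0,1],\qquad
U^-_1+\delta_1\leq u_1\leq U^+_1-\delta_1 .
\]
\end{lemma}

\begin{proof}
We construct $\psi_-$; the case of $\psi_+$ is symmetric. Let $\rho_-=\rho_*-\eps$. By
Assumption 1, for small $\eps$ we have $R(\rho_-)>0$ and $V>V(\rho_-)$ on $[0,\rho_-)$.
Hence there is $\delta_0>0$ such that $R(0)\geq5\delta_0$, $R(\rho_-)\geq5\delta_0$, and
\[
V(\rho)-V(\rho_-)\geq5\delta_0(\rho_--\rho)\qquad\text{on }[0,\rho_-].
\]
Solve $\psi''+R(\psi)=4\delta_0$ with $\psi(0)=\rho_-$ and $\psi'(0)=0$. As long as
$\psi\in[0,\rho_-]$,
\[
\tfrac12(\psi')^2=V(\psi)-V(\rho_-)-4\delta_0(\rho_--\psi)\geq\delta_0(\rho_--\psi).
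\]
So $\psi$ decreases and reaches $0$ at a finite point. Extend it by constants on both
sides. The extension is Lipschitz, and its only corner is convex, so
$\psi''+R(\psi)\geq4\delta_0$ in the sense of distributions. After a mollification and a
translation we obtain $\psi_-$ with $\psi_-''+R(\psi_-)\geq3\delta_0$.

Choose $r_0\geq1$ and $\mathsf v$ such that
$(\mathsf v+(d-1)/r_0)\|\psi_-'\|_\infty\leq\delta_0$. The discretization error of the
Laplacian is $O(1/N)$, uniformly in $\mathsf r$. Thus, for large $N$,
\[
\partial_sU^--N^2\Delta U^--R(U^-)\leq-\delta_0 .
\]
The comparison principle gives $\phi:=u-U^-\geq0$. Then
$\partial_s\phi\geq N^2\Delta\phi-C\phi+\delta_0$, and so $\phi_1\geq\delta_0e^{-C}$.
\end{proof}

\subsection{Defects}
Let $M=\lceil N\log N\rceil$. For $y\in\Z^d$ we consider the block
$\mathsf B_y=My+[-M/2,M/2)^d$ and the boxes
\begin{gather*}
K_y=\{z:|z-My|\leq(r_0+r_1)N\},\\
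I_y=\{z:|z-My|\leq3dM\},\qquad I_y^+=\{z:|z-My|\leq4dM\}.
\end{gather*}
Consider a time interval $[s_0,s_0+1]$. To keep track of the influence of the exterior
of $I_y^+$, we declare its sites \emph{infected} at all times. At time $s_0$ the sites of
$I_y^+$ are healthy. A stirring mark gives to each of its endpoints in $I_y^+$ the status
of the other endpoint. A flip mark infects its site if some site within distance $r$ is
infected. The infection, and the values at healthy sites, are determined by
$\eta_{s_0}$ and by the marks touching $I_y^+$.

\begin{definition}
Let $u$ solve \eqref{eq:closed} with $u_0=\eta^\ell_{s_0}$. The interval $[s_0,s_0+1]$ has
a \emph{defect} at $y$ if one of the following occurs.
\begin{enumerate}
\item[(i)] $|\eta^\ell_{s_0+1}(z)-u_1(z)|>a^{1/2}$ for some $z\in I_y$.
\item[(ii)] The set of $s\in[0,1]$ such that
$|\beta^\ell_z(\eta_{s_0+s})-R'(u_s(z))|>a^{1/2}$ for some $z\in I_y$ has Lebesgue measure
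larger than $2/N$.
\item[(iii)] At some time, a site within distance $\ell+2r$ of $I_y$ is infected.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:defect}
There is a negligible, deterministic $p'=p'(N)$ such that, given $\mathcal F_{s_0}$, the
set of defects is stochastically dominated by a Bernoulli product field of density $p'$.
\end{lemma}

\begin{proof}
The cardinality of $I_y^+$ is polynomial in $N$. By Theorem~\ref{thm:v} with large $j$,
the conditional probability of (i) is negligible. By the same theorem and
\eqref{eq:beta}, the expected measure of the part of the set in (ii) which lies in
$[1/N,1]$ is negligible. Markov's inequality then takes care of (ii).

For (iii), fix $K$ and let $\Theta(z)=\exp\{K\operatorname{dist}(z,\Z^d\setminus I^+_y)/N\}$.
On $I_y^+$ this is a minimum of exponentials of linear functions. Hence
$N^2\Delta\Theta\leq C_K\Theta$ at the sites whose neighbors all lie in $I_y^+$. Also,
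$\Theta\leq C_K$ within distance $r+2$ of the exterior. Let $\Sigma_s$ be the sum of
$\Theta$ over the infected sites of $I_y^+$ at time $s_0+s$. Its drift is at most
$C_K(\Sigma_s+N^2|I_y^+|)$, so $e^{-C_Ks}(\Sigma_s+N^2|I^+_y|)$ is a positive
supermartingale. Event (iii) forces $\sup_{s\leq1}\Sigma_s\geq e^{KM/(2N)}\geq N^{K/2}$.
Its probability is therefore at most $C_KN^{2-K/2}|I_y^+|$, and $K$ is arbitrary.

Given $\mathcal F_{s_0}$, the union of (i), (ii) and (iii) is determined by the marks
touching $I_y^+$. So the defects form a field whose range of dependence is at most $8d+1$.
By \cite[Theorem 1.3]{LSS}, such a field, with marginal probabilities at most $\xi$, is
dominated by a product field of density $C\xi^{\alpha}$, where $C,\alpha>0$ depend only on
$d$. This concludes the proof.
\end{proof}

\subsection{Comparison with oriented percolation}
Set
\[
t_1=\frac{2\sqrt d\,M}{\mathsf vN},\qquad m=\lceil t_1/\eps\rceil,\qquad
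\delta=e^{-N},\qquad T=\delta+m .
\]
Note that $T$ and $M/N$ are both of order $\log N$. We divide the $n$-th \emph{period}
$[nT,(n+1)T]$ into an initial interval of length $\delta$, followed by $m$ unit intervals.
We say that $y$ is a \emph{seed} at time $s$ if $|\eta_s^\ell-\rho_*|\leq\eps$ on $K_y$.

Let $\eta_*(z)=\lfloor\rho_*(z_1+1)\rfloor-\lfloor\rho_*z_1\rfloor$, so that
$|\eta_*^\ell-\rho_*|\leq\eps$ for large $N$. We classify the \emph{cell} $(y,n)$ according
to the marks touching $K_y+\Lambda$ during the initial interval of period $n$.
\begin{itemize}
\item It is \emph{quiet} if there are no such marks.
\item It is \emph{reset} if there is no stirring mark, and each $z\in K_y+\Lambda$ has exactly
one flip mark, with label $\eta_*(z)$ and $U\leq c_*$.
\item Otherwise it is \emph{disturbed}.
\end{itemize}
For large $N$ these types are i.i.d.\ over the cells, and those of period $n$ are independent
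of $\mathcal F_{nT}$. Each type has positive probability, and the probability of being
disturbed is negligible.

The cell $(y,n)$ is \emph{closed} if it is disturbed, or if one of the $m$ unit intervals of
period $n$ has a defect at $y$. It is a \emph{source} if it is reset and not closed.
Recursively, it is \emph{active} if it is a source, or if it is not closed, $n\geq1$, and one
of the cells $(y\pm e_1,n-1)$ is active.

\begin{lemma}\label{lem:active}
Let $N$ be large and let $(y,n)$ be active.
\begin{enumerate}
\item[(a)] At time $(n+1)T$ we have $|\eta^\ell(z)-\rho_*|\leq\eps$ for all $|z-My|\leq2M$. In
particular $y\pm e_1$ are seeds.
\item[(b)] The set of $s\in[nT+\delta+t_1,(n+1)T]$ such that $(z,s)\in\cB$ for some
$z\in\mathsf B_y$ has measure at most $2m/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $n$. At time $nT+\delta$, $y$ is a seed. Indeed, either the cell is reset,
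or it is quiet and $y$ was a seed at time $nT$ by (a).

Measure time from $nT+\delta$. Consider the barriers $U^\pm$ of Lemma~\ref{lem:barrier},
centered at $My$, with $\mathsf r(s)=\min\{r_0+\mathsf vs,\,2\sqrt d\,M/N\}$. Since $y$ is a
seed, $U^-_0\leq\eta^\ell\leq U^+_0$ on $\Z^d$. Suppose that $U^-_i\leq\eta^\ell\leq U^+_i$ at an
integer time $i<m$. By Lemma~\ref{lem:barrier}, the solution of \eqref{eq:closed} started there
stays between the barriers, and ends with a margin $\delta_1>a^{1/2}$. As (i) does not occur,
$U^-_{i+1}\leq\eta^\ell\leq U^+_{i+1}$ on $I_y$ at time $i+1$. Outside $I_y$ this is trivial,
because there $U^-=0$ and $U^+=1$.

For $s\geq t_1$ we have $U^\pm_s=\rho_*\pm\eps$ on $\{|z-My|\leq2M\}$, which proves (a). As (ii)
does not occur, \eqref{eq:eps} shows that on this box
$\beta^\ell_z\leq-\frac12(\kappa+\gamma_2)+a^{1/2}\leq-\gamma_2$, apart from a set of times of
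measure at most $2m/N$. The box contains the $N$-neighborhood of $\mathsf B_y$, so (b) follows.
\end{proof}

Fix an integer $J$, independent of $N$, such that $\theta JM/(2N)\geq C_1T$ for all large $N$.
Let $J'=(2J+1)^d$. A cell $(y,n)$ is \emph{safe} if all the $J'$ cells $(y',n)$ with
$|y'-y|\leq J$ are active.

\begin{lemma}\label{lem:perc}
Let $N$ be large and $\lambda=e^{C_1T}$. For a deterministic sequence $(y_i)_{i\geq0}$, let $Z_n$
be the number of $i<n$ such that $(y_i,i)$ is not safe. Then, uniformly in $\eta$ and in the
sequence,
\[
\E_\eta[\lambda^{Z_n}]\leq C_N2^n .
\]
Moreover, $\limsup_n\sup_\eta\P_\eta((0,n)\text{ is not active})$ is negligible.
\end{lemma}

\begin{proof}
Both $\lambda^{Z_n}$ and the indicator that $(0,n)$ is not active depend on finitely many cells,
and are increasing functions of the defects. We apply Lemma~\ref{lem:defect} to one unit interval
at a time, starting from the last. This allows us to replace all the defects by independent
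variables of density $p'$, independent of the types. The cells are then i.i.d. Each is closed with
a negligible probability $p>0$, and is a source with a probability $q=q(N)>0$. We extend this field
to negative times.

Explore backwards from a cell $(y,n)$. Let $\xi_0=\{y\}$ if it is not closed, and
$\xi_0=\emptyset$ otherwise. Let $\xi_{k+1}$ be the set of $y'\in(\xi_k+e_1)\cup(\xi_k-e_1)$ such
that $(y',n-k-1)$ is not closed. Then $(y,n)$ is active if and only if one of $\xi_0,\dots,\xi_n$
contains a source. Let $H=\min\{k:\xi_k=\emptyset\}$. The event $\{H=k\}$ depends only on the periods
$n-k,\dots,n$.

\smallskip
\emph{Step 1: finite clusters.} We claim that, for small $p$,
\begin{equation}\label{eq:peierls}
\P(H=k)\leq p^{(k+1)/3},\qquad k\geq0 .
\end{equation}
This is the contour argument of \cite[Section 10]{Du84}. The case $k=0$ is clear. If $H=k\geq1$,
draw the cluster in the plane, with the $e_1$-coordinate on the horizontal axis and the depth on the
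vertical axis. Surround each of its points by the unit $\ell^1$-ball. The outer boundary of the union
is a circuit through a prescribed vertex, with $j\geq2(k+1)$ edges. There are at most $3^j$ such
circuits. Half of the edges face the direction of increasing depth. Across each of these lies a closed
cell, and each closed cell accounts for at most two of them. Hence
$\P(H=k)\leq\sum_{j\geq2(k+1)}(3p^{1/4})^j$, which implies \eqref{eq:peierls}.

\smallskip
\emph{Step 2: long clusters without sources.} Let $G_n$ be the event that $H\geq n$ and that none of
$\xi_0,\dots,\xi_{n-1}$ contains a source. We claim that
\begin{equation}\label{eq:long}
\P(G_n)\leq C_N\,p^{n/6}.
\end{equation}
Choose $K=K(N)$ with $(1-q)^K\leq p$. Given the closed cells, the other cells are sources
independently, with probability at least $q$. So the part of $G_n$ on which $|\xi_k|>K$ for all
$\lfloor n/2\rfloor\leq k<n$ has probability at most $p^{n/2}$. On the other hand, given
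$1\leq|\xi_k|\leq K$, we have $H=k+1$ with probability at least $p^{2K}$. By \eqref{eq:peierls},
\[
\P(1\leq|\xi_k|\leq K)\leq p^{-2K}p^{(k+2)/3}.
\]
Summing over $k\geq\lfloor n/2\rfloor$ gives \eqref{eq:long}. The last assertion of the lemma follows
from \eqref{eq:peierls} and \eqref{eq:long}.

\smallskip
\emph{Step 3: recursion.} If $(y_{n-1},n-1)$ is safe, then $Z_n=Z_{n-1}$. Otherwise one of $J'$
prescribed cells of period $n-1$ is not active. For that cell, either $G_n$ occurs, or $H=k$ for some
$k\leq n-1$. In the second case we use $Z_n\leq k+1+Z_{n-1-k}$. The variable $Z_{n-1-k}$ depends only
on the periods $0,\dots,n-2-k$, so it is independent of $\{H=k\}$. Thus $z_n=\E[\lambda^{Z_n}]$
satisfies $z_0=1$ and
\[
z_n\leq z_{n-1}+J'\sum_{k=0}^{n-1}(\lambda p^{1/3})^{k+1}z_{n-1-k}+J'C_N(\lambda p^{1/6})^n .
\]
Now $\lambda$ is bounded by a power of $N$, while $p$ is negligible. So, for large $N$, we have
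$\lambda p^{1/6}\leq1$ and $J'\sum_{k\geq0}(\lambda p^{1/3})^{k+1}\leq\frac12$. By induction,
$z_n\leq\max\{1,2J'C_N\}\,2^n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bad}}
Let $n=\lceil t/T\rceil$. By \eqref{eq:hprop}, $h_t(z)\leq h_{nT}(z)$. Consider a path from $(x,0)$ to
$(z,nT)$ and cut it into its $n$ periods. Let $\mathsf B_{y_i}$ be the block in which the $i$-th piece
starts, so that $x\in\mathsf B_{y_0}$, and let $\mathsf B_{y_n}$ be the block of $z$. Let $l_i$ be the
sum of the norms of the jumps of the $i$-th piece. We claim that its contribution to \eqref{eq:h} is at
most
\begin{equation}\label{eq:piece}
2C_1\eps T+C_1T\,\one\{(y_i,i)\text{ is not safe}\}-\frac{\theta l_i}{2N}.
\end{equation}
This is clear if $(y_i,i)$ is not safe. If $l_i\geq JM$, it follows from the choice of $J$. In the
remaining case the piece only visits blocks whose cells are active. By Lemma~\ref{lem:active}(b), it
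then spends in $\cB$ a time at most $\delta+t_1+2J'm/N$, which is less than $2\eps T$ for large $N$.

We have $\sum_il_i\geq|z-x|$ and $l_i\geq M(|y_{i+1}-y_i|-1)_+$. Also, $\theta M/(4N)\geq1$ for large
$N$. Summing \eqref{eq:piece} over $i$, and bounding the supremum by a sum, we obtain
\[
e^{h_{nT}(z)}\leq e^{2C_1\eps nT}e^{-\theta|z-x|/(4N)}
\sum_{y_1,\dots,y_n}\lambda^{Z_n}\prod_{i=0}^{n-1}e^{-(|y_{i+1}-y_i|-1)_+}.
\]
Let $C_d=\sum_ye^{-(|y|-1)_+}$. By Lemma~\ref{lem:perc},
\[
\E_\eta\big[e^{h_t(z)}\big]\leq C_N\,e^{2C_1\eps nT}(2C_d)^n\,e^{-\theta|z-x|/(4N)}.
\]
For large $N$ we have $\log(2C_d)\leq(\gamma_1-\gamma)T$. Since $nT\leq t+T$, \eqref{eq:eps} gives the
first assertion. The limit \eqref{eq:dens} follows from Lemma~\ref{lem:active}(a) and the last assertion
of Lemma~\ref{lem:perc}, because $\eps$ can be taken arbitrarily small.\qed

\appendix
\section{Appendix}
Here we prove the algebraic lemmas and the $v$-function estimates used above. We write $\eta^B$ for
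$\eta$ flipped on the finite set $B$. Iterating $G(\eta^z)=G(\eta)+(1-2\eta(z))D_zG(\eta)$ gives
\begin{equation}\label{eq:taylor}
G(\eta^B)=\sum_{B'\subset B}\prod_{z\in B'}(1-2\eta(z))\,D_{B'}G(\eta).
\end{equation}

\subsection{The action of the generator}\label{ap:gen}
We prove Lemma~\ref{lem:gen}.

\smallskip
\textbf{The stirring part.} We have $(D_{\sigma_eB}F)(\eta^e)=D_B(F+\nabla_eF)(\eta)$. Therefore
\[
\cE_k(\eta^e)=\sum_{|B|=k}w(\sigma_eB)(D_BF+D_B\nabla_eF)^2(\eta).
\]
Since $\sum_e(w(\sigma_eB)-w(B))=\sum_{z\in B}\Delta w(z)$, it follows that
\begin{multline*}
L_0\cE_k-2\sum_Bw(B)D_BF\,D_BL_0F=\sum_{e,B}w(\sigma_eB)(D_B\nabla_eF)^2
+\sum_B\sum_{z\in B}\Delta w(z)(D_BF)^2\\
+2\sum_{e,B}\big(w(\sigma_eB)-w(B)\big)D_BF\,D_B\nabla_eF .
\end{multline*}
By \eqref{eq:adm}, $|w(\sigma_eB)-w(B)|\lesssim\theta N^{-1}w(B)$, and this difference vanishes unless
$e$ meets $B$. After multiplication by $N^2$, the right-hand side is thus at least
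$(1-C\theta)N^2\cG_k-C\theta\cE_k$.

\smallskip
\textbf{The flip part.} For any function $G$ we have $L_GG^2=2GL_GG+\sum_yc_y(D_yG)^2$. Hence
\[
L_G\cE_k-2\sum_Bw(B)D_BF\,L_GD_BF=\sum_Bw(B)\sum_{y\notin B}c_y(D_{B\cup\{y\}}F)^2\geq c_*k\,\cE_{k+1}.
\]
Adding the two parts and using $\partial_sF=-L_NF$ proves \eqref{eq:bochner}.

\smallskip
\textbf{The commutator.} The product rule reads
$D_x(GG')(\eta)=G(\eta)D_xG'(\eta)+D_xG(\eta)\,G'(\eta^x)$. Applying it repeatedly to
$L_GF=\sum_yb_yD_yF$, we find
\begin{equation}\label{eq:commfull}
[D_B,L_G]F(\eta)=\sum_{\emptyset\neq B'\subset B}\ \sum_yD_{B'}b_y(\eta)\,
(D_{B\setminus B'}D_yF)(\eta^{B'}).
\end{equation}
For $B=\{x\}$ this is $\sum_yD_xb_y(\eta)\varphi_y(\eta^x)$, and \eqref{eq:taylor} turns it into
\eqref{eq:comm1}.

In general, a term of \eqref{eq:commfull} vanishes unless all of $B'$ lies within distance $r$ of $y$.
By \eqref{eq:taylor}, $[D_B,L_G]F$ is then a combination, with bounded coefficients, of boundedly many
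terms $D_{B''}F(\eta)$. In each of them $1\leq|B''|\leq k+1$, and every point of $B$ is within distance
$r$ of $B''$. Thus $w(B)\lesssim w(B'')$, and each $B''$ arises from boundedly many sets $B$. This proves
\eqref{eq:comm}.\qed

\subsection{Treating exchanges of distant sites}\label{ap:ex}
We prove Lemma~\ref{lem:W}. We assume $\ell\geq\max(r,2)$. For $z\in\Lambda\setminus\{0\}$ and
$y\in\Z^d$, let $X_{y,z}(\eta)$ be the maximum of $(\nabla_{y,y+z}F(\eta'))^2$ over the configurations
$\eta'$ which differ from $\eta$ in at most two sites of $y+\Lambda$. We first show that
\begin{equation}\label{eq:move}
\sum_yw(y)X_{y,z}\lesssim\ell^2\sum_{k=1}^6\cG_k .
\end{equation}

We use a moving particle argument, as in \cite{Qu}, arranged so that only a few sites are modified at any
step. Fix a shortest lattice path from $0$ to $z$, translate it by $y$, and label its sites $0,\dots,n$,
where $n\leq d\ell$. If $\eta'(0)=\eta'(n)$ there is nothing to estimate. By the symmetry between particles
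and holes, suppose that $\eta'(0)=1$ and $\eta'(n)=0$. Let $i_1<\dots<i_j=n$ be the empty sites of $\eta'$
on the path, and let $i_0=0$. For $k=0,\dots,j-1$ in turn, move the hole at $i_{k+1}$ back to $i_k$ by
nearest neighbor exchanges.

This procedure uses each edge of the path once, and it ends at $(\eta')^{y,y+z}$. Every intermediate
configuration differs from $\eta'$ only at $0$, $i_k$, $i_{k+1}$ and the position of the moving hole. It
therefore differs from $\eta$ in at most six sites of $y+\Lambda$. By the Cauchy-Schwarz inequality and
\eqref{eq:taylor},
\[
X_{y,z}\lesssim\ell\sum_{e\text{ in the path}}\ \sum_{B\subset y+\Lambda,\ |B|\leq6}
(D_B\nabla_eF(\eta))^2 .
\]
The term $B=\emptyset$ can be omitted. Indeed, if $\nabla_eF(\eta)\neq0$ and $x\in e$, then
$\nabla_eF(\eta^x)=0$, so that $|\nabla_eF(\eta)|=|D_x\nabla_eF(\eta)|$. For the other terms,
$w(y)\lesssim w(B)$. Finally, each edge belongs to the path for at most $d\ell$ values of $y$. This proves
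\eqref{eq:move}.

Now let $y'\neq y$. The function $\varphi_{y'}$ does not depend on $\eta(y')$, and it is affine in $\eta(y)$
with slope $D_yD_{y'}F$. Since $D_y\nabla_{y,y'}F(\eta)=\varphi_{y'}(\eta^{y,y'})-\varphi_y(\eta)$, we get
\begin{equation}\label{eq:id1}
\varphi_y-\varphi_{y'}=-D_y\nabla_{y,y'}F+(\eta(y')-\eta(y))D_yD_{y'}F .
\end{equation}
The same identity for $D_xF$, with $x\notin\{y,y'\}$, reads
\begin{equation}\label{eq:id2}
D_xD_yF=D_xD_{y'}F-D_xD_y\nabla_{y,y'}F+(\eta(y')-\eta(y))D_xD_yD_{y'}F .
\end{equation}
For $y'\in y+\Lambda$ and $|x-y|\leq r$, the squares of the terms containing $\nabla_{y,y'}$ are at most
$16X_{y,y'-y}$.

We square \eqref{eq:id1}, average over $y'\in y+\Lambda$, and sum against $w(y)$. This bounds the first
part of $\cW$ by $C(\ell^{-d}\cE_2+\ell^2\sum_{k\leq6}\cG_k)$. Next we square \eqref{eq:id2}, average over
$y'\in(y+\Lambda)\setminus\{x,y\}$, and sum over $0<|x-y|\leq r$. This gives
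\[
\sum_xw(x)\sum_{0<|y-x|\leq r}(D_xD_yF)^2\lesssim\ell^{-d}(\cE_2+\cE_3)+\ell^2\sum_{k=1}^6\cG_k .
\]
By \eqref{eq:id1} with $y'=x$, the remaining part of $\cW$ obeys the same bound. Hence
\[
\cW\lesssim\big(\ell^{-d}a^{-1}+\ell^2a^{-5}N^{-2}\big)\cD\lesssim a\cD,
\]
because $a=\ell^{-1/2}$ and $\ell^5\leq N^2$.\qed

\subsection{Proof of the $v$-function estimates}\label{ap:v}
We use the standard random walk bound $|S_\tau\zeta(x)-S_\tau\zeta(y)|\lesssim|x-y|(1+\tau)^{-1/2}$, valid
for $0\leq\zeta\leq1$.

\begin{proof}[Proof of Lemma \ref{lem:v}]
Let $\mathcal L$ be the generator of two labelled stirring particles. By duality, $v(\cdot,\cdot,0)=0$ and
\[
\partial_\tau v(x,y,\tau)=\mathcal Lv(x,y,\tau)
-\one\{|x-y|_2=1\}\big(S_\tau\zeta_0(x)-S_\tau\zeta_0(y)\big)^2 .
\]
By Duhamel's formula, it suffices to show that the two particles are neighbors at time $\tau$ with
probability $O((1+\tau)^{-1/2})$, uniformly in their starting points.

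Their difference is a random walk on the connected infinite graph $\Z^d\setminus\{0\}$, in which opposite
unit vectors are joined by an extra edge. Its rates are symmetric and at least $1$. Let $q_\tau$ be its
kernel and $\mu=q_\tau(z,z)$. By the spectral theorem, the Dirichlet form of $q_\tau(z,\cdot)$ is at most
$\mu/\tau$. Since $q_\tau(z,\cdot)$ has mass one, there is a path of at most $2/\mu$ edges from $z$ to a site
where $q_\tau(z,\cdot)\leq\mu/2$. So the Dirichlet form is at least $\mu^3/8$, and $\mu^2\leq8/\tau$. To
conclude we use $q_\tau(z,z')^2\leq q_\tau(z,z)q_\tau(z',z')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:v}]
We write $\|\cdot\|_j$ for the $\mathbb L^j$-norm. By linearity we may assume that $g=\prod_{z\in A}\eta(z)$.

\smallskip
\emph{Step 1: pure stirring.} Let $\tau=\ell^4$. By \cite[Theorems 4.9 and 5.2]{BBL}, the law of $\zeta_\tau$
is negatively associated: increasing functions of disjoint finite sets of sites have non-positive covariance.
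This has two consequences.

First, for distinct sites $z_1,\dots,z_k$, both $\prod_{i>1}\zeta(z_i)$ and
$\sum_{i>1}\zeta(z_i)-\prod_{i>1}\zeta(z_i)$ are increasing. Hence, as in \cite{Ne},
\[
\Big|\operatorname{Cov}\Big(\zeta_\tau(z_1),\prod_{i>1}\zeta_\tau(z_i)\Big)\Big|
\leq\sum_{i>1}|v(z_1,z_i,\tau)|\lesssim\ell^{-1}.
\]
By induction on $k$ and the gradient bound for $S_\tau$, we get
$|\E[g_y(\zeta_\tau)]-\widetilde g(S_\tau\zeta_0(x))|\lesssim\ell^{-1}$ for $y\in x+\Lambda$.

Second, the sum defining $g^\ell_x$ splits into boundedly many sums of increasing functions with disjoint
supports. The Laplace transform of each of these sums is at most the product of the individual transforms,
so Hoeffding's inequality applies. Altogether,
$\|g^\ell_x(\zeta_\tau)-\widetilde g(S_\tau\zeta_0(x))\|_j\lesssim a$. Using this also for the function
$\zeta(0)$, we obtain
\[
\|g_x^\ell(\zeta_\tau)-\widetilde g(\zeta^\ell_\tau(x))\|_j\lesssim a .
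\]

\smallskip
\emph{Step 2: local equilibrium.} Let $s\geq1/N$, so that $s':=s-\tau/N^2\geq0$. Condition on
$\mathcal F_{s'}$, and let $\zeta$ be obtained from $\eta_{s'}$ by applying only the stirring marks in
$[s',s]$. We can have $\eta_s(z)\neq\zeta(z)$ only if the stirring trajectory ending at $z$ meets a flip mark
in $[s',s]$. Given the stirring marks, these events are independent and have probability $O(1/N)$. So the
fraction of such sites in a box of side of order $\ell$ is $O(a)$ in $\mathbb L^j$. By Step 1,
\begin{equation}\label{eq:oneblock}
\|g^\ell_x(\eta_s)-\widetilde g(\eta^\ell_s(x))\|_j\lesssim a,\qquad s\geq1/N .
\end{equation}

\smallskip
\emph{Step 3: the closed equation.} Fix $t\leq1$ and $x$, and let
$\phi_s=S_{N^2(t-s)}(|\Lambda|^{-1}\one_{x+\Lambda})$. We have $L_N\eta(y)=N^2\Delta\eta(y)+b_y$. Dynkin's formula
for $\sum_y\phi_s(y)\eta_s(y)$ thus gives
\[
\eta_t^\ell(x)=S_{N^2t}\eta^\ell_0(x)+\int_0^tS_{N^2(t-s)}\big[b^\ell_\cdot(\eta_s)\big](x)\,ds+\mathcal M_t ,
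\]
where $\mathcal M$ is a martingale with jumps at most $|\Lambda|^{-1}$. Its predictable quadratic variation is
bounded by
\[
\int_0^t\Big(N^2\sum_{e=\{y,y'\}}(\phi_s(y)-\phi_s(y'))^2+c^*\sum_y\phi_s(y)^2\Big)ds\lesssim|\Lambda|^{-1},
\]
by the energy identity for the heat equation. The Burkholder--Rosenthal inequality yields
$\|\mathcal M_t\|_j\lesssim a$. We subtract the mild form of \eqref{eq:closed}, and use \eqref{eq:oneblock} for
the function $b_0$. Since $R$ is Lipschitz on $[0,1]$,
\[
\sup_x\|\eta_t^\ell(x)-u_t(x)\|_j\lesssim a+\int_0^t\sup_x\|\eta_s^\ell(x)-u_s(x)\|_j\,ds .
\]
Gronwall's inequality and \eqref{eq:oneblock} complete the proof.
\end{proof}

\end{document}
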